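\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[hmargin=2.5cm,vmargin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\rise}[2]{{#1}^{\overline{#2}}}

\begin{document}
\title{Diagonal sections of boxes have unimodal $h^*$-vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study lattice points in the sections of a lattice box that are orthogonal to $(1,\ldots,1)$. We prove that the $h^*$-vector of every such section is unimodal, in every dimension, and we confine its peak to two explicit consecutive positions. This settles the unimodality conjecture of De Loera, Haws and K\"oppe for all hypersimplices, and shows that every algebra of Veronese type has a unimodal $h$-vector. The decreasing part follows from a decay estimate for generalized Eulerian numbers, obtained by induction along an extension of the recursion for the Laplace--P\'olya integral. The increasing part follows by writing consecutive differences as dimensions of cohomology groups.
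\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $n\geq2$, let $\cc=(c_1,\ldots,c_n)$ be a vector of positive integers with sum $C$, and let $k$ be an integer with $0<k<C$. We consider the $(n-1)$-dimensional lattice polytope
\[
P_{k,\cc}=\big\{x\in\R^n:\ 0\leq x_j\leq c_j\text{ for all }j,\quad x_1+\cdots+x_n=k\big\}.
\]
For $\cc=(1,\ldots,1)$ this diagonal section of the unit cube is the \emph{hypersimplex} $\Delta_{k,n}$. Let $E(m)$ be the number of lattice points in $mP_{k,\cc}$. The \emph{$h^*$-vector} $(h_0,\ldots,h_{n-1})$ of $P_{k,\cc}$ is defined by
\begin{equation}\label{eq:hdef}
\sum_{m\geq0}E(m)z^m=\frac{h_0+h_1z+\cdots+h_{n-1}z^{n-1}}{(1-z)^n}.
\end{equation}
It is also the $h$-vector of the \emph{algebra of Veronese type} generated by the monomials of degree $k$ whose exponent vectors are bounded by $\cc$, see \cite{DNH,FM}.

The question is whether this vector is unimodal, that is, first non-decreasing and then non-increasing. In 2009, De Loera, Haws and K\"oppe~\cite[Conjecture 2]{DHK} conjectured unimodality for the base polytope of every matroid. Hypersimplices are the base polytopes of the uniform matroids, and even this basic case has remained open. The broader conjecture that every polytope with the integer decomposition property has a unimodal $h^*$-vector was recently disproved by Ferroni~\cite{Ferroni}.

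Katzman~\cite{Katzman} gave an alternating formula for the numbers $h_i$. Combinatorial interpretations were found for hypersimplices by Li~\cite{Li} and by Kim~\cite{Kim}, who proved a conjecture of Early~\cite{Early}, and for all $\cc$ by Ferroni and McGinnis~\cite{FM}. Unimodality is known for $\Delta_{2,n}$ \cite{DHK}, where real-rootedness holds as well \cite{FJS}; see Fu~\cite{Fu} for recent work on rank two. It is also known for dilated simplices \cite{Brenti} and in the Gorenstein case \cite{BR}. In general, the existence of a regular unimodular triangulation shows that $h_i\geq h_{i+1}$ for $i\geq\lfloor n/2\rfloor$, see \cite{Athanasiadis}. A recent preprint~\cite{Zhang}, which we know only through its citation in \cite{Fu}, announces eventual unimodality for hypersimplices.

We answer the question for all values of the parameters. Throughout the paper, let
\begin{equation}\label{eq:p}
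\rho=\max\Big\{2,\ \Big\lceil\frac nk\Big\rceil,\ \Big\lceil\frac n{C-k}\Big\rceil\Big\}
\qquad\text{and}\qquad
p=\Big\lceil\frac{n-\rho}2\Big\rceil .
\end{equation}

\begin{theorem}\label{thm:main}
For all $n\geq2$, all $\cc$ and all $0<k<C$, the $h^*$-vector of $P_{k,\cc}$ satisfies
\[
h_0\leq h_1\leq\cdots\leq h_p\qquad\text{and}\qquad h_{p+1}\geq h_{p+2}\geq\cdots\geq h_{n-1}.
\]
In particular, it is unimodal, and its maximum is attained at $p$ or at $p+1$.
\end{theorem}

\begin{corollary}\label{cor:main}
Every hypersimplex has a unimodal $h^*$-vector, and every algebra of Veronese type has a unimodal $h$-vector.
\end{corollary}

A related estimate appears in the work of Ambrus and G\'argy\'an~\cite{AG}. They reduce questions about volumes of cube sections to a bound on the ratio of neighbouring values of the Laplace--P\'olya integral
\[
J_n(r)=\frac1\pi\int_{-\infty}^\infty\Big(\frac{\sin u}u\Big)^n\cos(ru)\,\mathrm du .
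\]
They prove that bound by induction along Thompson's recursion~\cite{Thompson}
\begin{equation}\label{eq:Thompson}
(n-1)J_n(r)=\frac{n+r}2J_{n-1}(r+1)+\frac{n-r}2J_{n-1}(r-1).
\end{equation}
We prove a bound of similar form for lattice points. The $h^*$-vector turns out to be a positive combination of sequences that satisfy a shifted form of \eqref{eq:Thompson}. One decay estimate holds for all of these sequences, and therefore for their sum.

\begin{theorem}\label{thm:decay}
For $p+1\leq i\leq n-2$,
\begin{equation}\label{eq:decay}
h_{i+1}\leq\frac{(p+2)(n-1-i)}{(i+1)(n-2-p)}\;h_i .
\end{equation}
\end{theorem}

The factor in \eqref{eq:decay} equals $1$ for $i=p+1$ and decreases with $i$. The estimate begins early enough to be complemented by the following result, whose proof uses the representations of $\mathrm{SL}_2$.

\begin{theorem}\label{thm:growth}
If $i\geq0$ and $n-2i-1\geq\rho$, then $h_i\leq h_{i+1}$.
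\end{theorem}

Theorem~\ref{thm:decay} is proved in Sections~\ref{sec:Euler} and~\ref{sec:decay}, and Theorem~\ref{thm:growth} in Section~\ref{sec:growth}. They are combined in Section~\ref{sec:peak}. For further background on unimodality in Ehrhart theory we refer to the surveys \cite{Braun,FH}.

\section{Preliminaries}\label{sec:prelim}

Write $[n]=\{1,\ldots,n\}$, and $c(J)=\sum_{j\in J}c_j$ for $J\subseteq[n]$. Inclusion--exclusion over the violated upper bounds gives the known formula \cite{Katzman,FM}
\begin{equation}\label{eq:E}
E(m)=\sum_{J:\,c(J)<k}(-1)^{|J|}\binom{(k-c(J))m-|J|+n-1}{n-1}\qquad(m\geq0).
\end{equation}
Since $k<C$, only sets with $|J|\leq n-1$ occur. Hence the binomial coefficients may be read either as polynomials in $m$ or as coefficients of $(1-z)^{-n}$.

For integers $t\geq1$ and $s$, let $T_t(s)$ be the coefficient of $z^s$ in $(1+z+\cdots+z^{t-1})^n$. This is a discrete Laplace--P\'olya integral:
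\[
T_t(s)=\frac1\pi\int_{-\pi/2}^{\pi/2}\Big(\frac{\sin tu}{\sin u}\Big)^n\cos\big((n(t-1)-2s)u\big)\,\mathrm du .
\]
Let $0\leq e\leq n-1$. Retaining the exponents divisible by $t$ in the identity
\[
(1-z^t)^n\cdot\frac{z^e}{(1-z)^n}=z^e(1+z+\cdots+z^{t-1})^n
\]
shows that
\[
(1-z)^n\sum_{m\geq0}\binom{tm-e+n-1}{n-1}z^m=\sum_{i\geq0}T_t(ti-e)z^i .
\]
Together with \eqref{eq:hdef} and \eqref{eq:E}, this yields
\begin{equation}\label{eq:h}
h_i=\sum_{J:\,c(J)<k}(-1)^{|J|}\,T_{k-c(J)}\big((k-c(J))i-|J|\big).
\end{equation}
The map $x\mapsto\cc-x$ takes $P_{k,\cc}$ to $P_{C-k,\cc}$, so these two polytopes have the same $h^*$-vector.

We need two classical facts about a non-zero polynomial $f(z)=\sum_{i=0}^Nf_iz^i$ with non-negative coefficients and only real zeros.
\begin{itemize}
\item \emph{Newton's inequalities.} The sequence $f_i/\binom Ni$ is log-concave and has no internal zeros. In particular, $(f_i)$ is unimodal.
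\item \emph{Darroch's theorem} \cite{Darroch}. Every index at which $f_i$ is maximal differs from the \emph{mean} $f'(1)/f(1)$ by less than $1$.
\end{itemize}

\section{Properties of generalized Eulerian numbers}\label{sec:Euler}

Let $\rise xb=x(x+1)\cdots(x+b-1)$, with $\rise x0=1$. Given positive integers $\bb=(b_1,\ldots,b_s)$ with sum $n$, the expression $\frac1m\prod_j\rise m{b_j}$ is a polynomial of degree $n-1$ in $m$. Define $A_\bb(z)=\sum_{i=0}^{n-1}A_\bb(i)z^i$, where $A_\bb(i)$ will always denote a coefficient, by
\begin{equation}\label{eq:Ab}
\sum_{m\geq0}\Big(\frac1m\prod_{j=1}^s\rise m{b_j}\Big)z^m=\frac{A_\bb(z)}{(1-z)^n}.
\end{equation}
For $\bb=(1,\ldots,1)$ we obtain the Eulerian numbers $A_\bb(i)=(n-1)!\,J_n(2i-n)$. In general, $A_\bb$ is a cyclic version of the descent polynomial of a multiset. The real-rootedness asserted below is of the kind proved by Simion~\cite{Simion} and Brenti~\cite{Brenti}; we include the argument because the same induction gives the mean.

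\begin{lemma}\label{lem:Ab}
The polynomial $A_\bb$ has non-negative coefficients and only real zeros. Its mean is
\begin{equation}\label{eq:mean}
\mu_\bb=\frac{n^2-\sum_jb_j^2}{2(n-1)}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $b_1$ is a largest part. Write $\frac1m\prod_j\rise m{b_j}=\prod_{\nu=1}^{n-1}(m+\alpha_\nu)$, where the numbers $\alpha_\nu$ are listed in the order
\[
1,\ldots,b_1-1;\quad0,\ldots,b_2-1;\quad\ldots;\quad0,\ldots,b_s-1 .
\]
Let $F_\nu(z)/(1-z)^\nu$ be the generating function of the product of the first $\nu-1$ factors. Thus $F_1=1$ and $F_n=A_\bb$. Applying the operator $z\frac{\mathrm d}{\mathrm dz}+\alpha_\nu$ gives
\begin{equation}\label{eq:rec}
F_{\nu+1}=\big(\alpha_\nu+(\nu-\alpha_\nu)z\big)F_\nu+z(1-z)F_\nu' .
\end{equation}
In terms of the coefficients $F_{\nu,i}$ of $F_\nu$, this reads
\begin{equation}\label{eq:reccoef}
F_{\nu+1,i}=(i+\alpha_\nu)F_{\nu,i}+(\nu+1-i-\alpha_\nu)F_{\nu,i-1},
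\end{equation}
which reduces to \eqref{eq:Thompson} when all the $\alpha_\nu$ vanish. We argue by induction on $\nu$.

For $\nu<b_1$ we have $\alpha_\nu=\nu$, so $F_1,\ldots,F_{b_1}$ are positive constants. Each further step raises the degree by at most one. Hence $\deg F_\nu\leq\nu-b_1<\nu-\alpha_\nu$ for $b_1\leq\nu<n$, and \eqref{eq:reccoef} preserves non-negativity.

Suppose that $F_\nu$ has only real zeros $-\xi_1,-\xi_2,\ldots$, where necessarily $\xi_j\geq0$. By \eqref{eq:rec},
\[
\frac{F_{\nu+1}(z)}{(1-z)F_\nu(z)}=\alpha_\nu+\frac{\nu z}{1-z}+\sum_j\frac z{z+\xi_j}.
\]
The right side has positive imaginary part whenever $z$ does. So $F_{\nu+1}$ has only real zeros.

Finally, \eqref{eq:rec} gives $F_{\nu+1}(1)=\nu F_\nu(1)$ and $F_{\nu+1}'(1)=(\nu-\alpha_\nu)F_\nu(1)+(\nu-1)F_\nu'(1)$. The means $\mu_\nu$ of the $F_\nu$ therefore satisfy $\nu\mu_{\nu+1}=(\nu-1)\mu_\nu+\nu-\alpha_\nu$. Summing over $\nu$, we obtain $(n-1)\mu_n=\binom n2-\sum_j\binom{b_j}2$, which is \eqref{eq:mean}.
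\end{proof}

\begin{corollary}\label{cor:ratio}
If the integers $q$ and $i$ satisfy $\mu_\bb\leq q\leq i\leq n-2$, then
\[
A_\bb(i+1)\leq\frac{(q+1)(n-1-i)}{(i+1)(n-1-q)}\,A_\bb(i).
\]
\end{corollary}

\begin{proof}
Assume that $A_\bb(i+1)>0$, as otherwise there is nothing to prove. The support of the coefficient sequence is an interval, and it contains an index not exceeding $\mu_\bb$. Hence it contains $q,\ldots,i+1$. By Darroch's theorem, all maximal coefficients have index at most $q$, so $A_\bb(q+1)\leq A_\bb(q)$. Newton's inequalities with $N=n-1$ now give
\[
\frac{(i+1)A_\bb(i+1)}{(n-1-i)A_\bb(i)}\leq\frac{(q+1)A_\bb(q+1)}{(n-1-q)A_\bb(q)}\leq\frac{q+1}{n-1-q}.\qedhere
\]
\end{proof}

\section{The $h^*$-vector decays after the peak}\label{sec:decay}

A \emph{decorated partition} is a cyclically ordered partition of $[n]$ into non-empty blocks $B$, together with positive integers $\ell(B)$ whose sum is $k$. It is \emph{compatible} if $\ell(B)<c(B)$ for every block. These are the objects used in \cite{Early,Kim,FM}, where they are counted by winding number. We weight them by their block sizes instead. The marking argument in the next proof is adapted from Kim~\cite{Kim}.

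\begin{proposition}\label{prop:mixture}
As polynomials in $m$,
\begin{equation}\label{eq:mixture}
(n-1)!\,m\,E(m)=\sum_{\pi}\ \prod_{B\in\pi}\rise m{|B|},
\end{equation}
where $\pi$ runs over the compatible decorated partitions. Consequently, if $\bb(\pi)$ denotes the list of block sizes of $\pi$, then
\begin{equation}\label{eq:hmixture}
(n-1)!\,h_i=\sum_\pi A_{\bb(\pi)}(i).
\end{equation}
\end{proposition}

\begin{proof}
The exponential generating function of $\rise xb$ is $(1-u)^{-x}$. Taking its $t$-th power and its reciprocal shows that, for every finite set $S$,
\begin{equation}\label{eq:egf}
\sum_{f:S\to\Z/t\Z}\ \prod_{y\in\Z/t\Z}\rise x{|f^{-1}(y)|}=\rise{(tx)}{|S|},
\qquad
\sum_{(B_1,\ldots,B_s)}(-1)^s\prod_{j=1}^s\rise x{|B_j|}=\rise{(-x)}{|S|}.
\end{equation}
The second sum runs over the ordered partitions of $S$ into non-empty blocks.

Apply inclusion--exclusion to the right side of \eqref{eq:mixture}. It becomes a sum over all decorated partitions in which some blocks are marked. Each marked block must satisfy $\ell(B)\geq c(B)$, and it contributes an extra factor $-1$. Let $J$ be the union of the marked blocks. Since $c(J)\leq k<C$, some block is unmarked, and so $t=k-c(J)\geq1$.

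Fix $J$, and put $e=|J|$. Subtract $c(B)$ from $\ell(B)$ for each marked block. The decorations now have sum $t$, and their only other restrictions are that they are non-negative on marked blocks and positive on unmarked ones. Place the blocks on $\Z/t\Z$ in their cyclic order, with the successor of $B$ lying $\ell(B)$ steps after $B$. There are $t$ choices for the position of the block containing $1$.

In such a placement, each site carries a possibly empty ordered list of blocks contained in $J$, followed by at most one block disjoint from $J$. Conversely, every arrangement of $[n]$ of this form arises exactly once. Indeed, the last block at an occupied site is decorated by the distance to the next occupied site (which is $t$ if only one site is occupied), and all other blocks are decorated by $0$.

By the second identity in \eqref{eq:egf}, a site that receives $u$ given elements of $J$ and $v$ given elements outside $J$ contributes $\rise{(-m)}u\,\rise mv$. By the first identity, the total contribution of $J$ is
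\[
\frac1t\,\rise{(-tm)}e\,\rise{(tm)}{n-e}
=(-1)^e\,m\prod_{j=1-e}^{n-1-e}(tm+j)
=(-1)^e\,m\,(n-1)!\binom{tm-e+n-1}{n-1}.
\]
Summing over $J$ and comparing with \eqref{eq:E} proves \eqref{eq:mixture}. Dividing by $m$ and using \eqref{eq:Ab} gives \eqref{eq:hmixture}.
\end{proof}

For example, $\Delta_{2,4}$ has one compatible decorated partition with a single block, and three with two blocks of size two. Here $A_{(4)}(z)=6$ and $A_{(2,2)}(z)=4z+2z^2$, so \eqref{eq:hmixture} gives the $h^*$-vector $(1,2,1,0)$.

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
By symmetry we may assume that $k\leq C-k$. Put $\lambda=\max\{1,n/k\}$, so that $\rho\leq\lambda+1$. A decorated partition has at most $\min\{n,k\}$ blocks. By the Cauchy--Schwarz inequality, its block sizes satisfy $\sum_jb_j^2\geq n\lambda$. Hence \eqref{eq:mean} gives
\[
2\mu_\bb\leq\frac{n(n-\lambda)}{n-1}=n-\lambda+\frac{n-\lambda}{n-1}\leq n-\lambda+1\leq n-\rho+2\leq2(p+1).
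\]
Thus Corollary~\ref{cor:ratio} applies with $q=p+1$ to every term of \eqref{eq:hmixture}. Adding these inequalities yields \eqref{eq:decay}.
\end{proof}

\section{The $h^*$-vector grows up to the peak}\label{sec:growth}

Fix $i$ as in Theorem~\ref{thm:growth}, and put $a=n-2i-1$. Then
\begin{equation}\label{eq:a}
2\leq a\leq n-1,\qquad ak\geq n,\qquad a(C-k)\geq n .
\end{equation}
By \eqref{eq:h}, the difference $h_{i+1}-h_i$ is an alternating sum of differences of the numbers $T_t(s)$. Up to sign, each of the latter is a multiplicity in a representation of $\mathrm{SL}_2$. We will identify the whole sum with the Euler characteristic of a complex whose cohomology lies in degree zero.

Let $G=\mathrm{SL}_2(\mathbb C)$ act diagonally on $Y=(\PP^1)^{n+2}$, whose points we write as $y=(y_0,\ldots,y_{n+1})$. Give the indices the weights
\[
w_0=a-1,\qquad w_1=\cdots=w_{n+1}=1 .
\]
The total weight $W=n+a$ is odd. Call a set $I$ of indices \emph{heavy} if its weight $w(I)$ exceeds $W/2$. By \eqref{eq:a}, no singleton is heavy. The \emph{clusters} of $y$ are the maximal sets of indices on which its coordinates agree. Let $U\subset Y$ be the non-empty open set of points without a heavy cluster.

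We use the following standard facts from geometric invariant theory~\cite{MFK}. Since $W$ is odd, $U$ is both the stable and the semistable locus for the weights $w$. Its points have at least three clusters, so $\mathrm{PGL}_2$ acts freely on $U$. The quotient $Z$ is a smooth projective variety of dimension $n-1$, and $U\to Z$ is a principal $\mathrm{PGL}_2$-bundle. A line bundle $\cL=\cO(d_0,\ldots,d_{n+1})$ of even total degree descends to a line bundle on $Z$, which we denote by the same symbol, and
\[
H^q(Z,\cL)=H^q(U,\cL)^G .
\]
Since $G$ acts trivially on the determinant of its Lie algebra, the canonical bundle of $Z$ is $\omega=\cO(-2,\ldots,-2)$.

For integers $t$ and $e$, and for $j\in[n]$, define
\begin{gather*}
r(t,e)=at-n+2e,\qquad\cL(t,e)=\cO\big(r(t,e)-1,\,t-1,\ldots,t-1\big),\\
\cM_j=\cO(ac_j-2,\,c_j,\ldots,c_j).
\end{gather*}
These bundles have even total degree because $a+n+1$ is even. Directly from the definitions,
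\begin{equation}\label{eq:rules}
\cL(t,e)\otimes\cM_j^{-1}=\cL(t-c_j,e+1),\qquad\omega\otimes\cL(t,e)^{-1}=\cL(-t,n-e).
\end{equation}
Call the pair $(t,e)$ \emph{admissible} if $t\geq0$, $0\leq e\leq n-1$ and $(t,e)\neq(0,0)$. We need three lemmas, which are proved after the theorem.

\begin{lemma}\label{lem:restrict}
If $(t,e)$ is admissible, then $H^q(Z,\cL(t,e))\cong H^q(Y,\cL(t,e))^G$ for every $q$.
\end{lemma}

\begin{lemma}\label{lem:chi}
Let $(t,e)$ be admissible. Then $H^q(Z,\cL(t,e))$ vanishes for $q\geq2$, and also for $q=1$ if $r(t,e)\geq0$. If $t\geq1$, then
\[
\chi\big(Z,\cL(t,e)\big)=T_t\big(t(i+1)-e\big)-T_t(ti-e).
\]
\end{lemma}

\begin{lemma}\label{lem:gg}
Each $\cM_j$ is globally generated on $Z$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
By Lemma~\ref{lem:gg}, we can successively choose sections $\sigma_j$ of $\cM_j$ so that $\sigma_j$ vanishes identically on no component of the common zero set of $\sigma_1,\ldots,\sigma_{j-1}$. As $\dim Z=n-1$, the sections $\sigma_1,\ldots,\sigma_n$ have no common zero. Their Koszul complex is therefore exact. Let $\cK$ be its tensor product with $\cL(k,0)$. By \eqref{eq:rules}, the term of $\cK$ in degree $-e$ is
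\[
\bigoplus_{|J|=e}\cL_J,\qquad\text{where }\ \cL_J=\cL\big(k-c(J),|J|\big),\quad J\subseteq[n].
\]
The differential maps $\cL_J$ into the summands $\cL_{J\setminus\{j\}}$ with $j\in J$. Hence the summands with $c(J)<k$ form a subcomplex $\cK_+$. The quotient $\cK_-$ consists of the summands with $c(J)\geq k$. Exactness of $\cK$ gives isomorphisms of hypercohomology groups
\begin{equation}\label{eq:shift}
\HH^u(Z,\cK_+)\cong\HH^{u-1}(Z,\cK_-).
\end{equation}
In the spectral sequence that computes the hypercohomology of either complex from its terms, $H^q(Z,\cL_J)$ lies in total degree $q-|J|$.

First let $c(J)<k$. Then $(k-c(J),|J|)$ is admissible, so only $q\leq1$ contributes. The total degree can be positive only if $J=\emptyset$ and $q=1$. That group vanishes by Lemma~\ref{lem:chi}, because $r(k,0)=ak-n\geq0$. Therefore
\begin{equation}\label{eq:above}
\HH^u(Z,\cK_+)=0\qquad\text{for }u>0 .
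\end{equation}

Now let $c(J)\geq k$. By Serre duality and \eqref{eq:rules}, $H^q(Z,\cL_J)$ is dual to
\[
H^{n-1-q}\big(Z,\cL(c(J)-k,\,n-|J|)\big).
\]
The pair $(c(J)-k,n-|J|)$ is admissible, since $J\neq\emptyset$ and $C>k$. So only $q\geq n-2$ contributes. The total degree can be less than $-1$ only if $J=[n]$ and $q=n-2$. That group is dual to $H^1(Z,\cL(C-k,0))$, which vanishes because $r(C-k,0)=a(C-k)-n\geq0$. Thus $\HH^u(Z,\cK_-)=0$ for $u<-1$, and \eqref{eq:shift} gives
\begin{equation}\label{eq:below}
\HH^u(Z,\cK_+)=0\qquad\text{for }u<0 .
\end{equation}
Combining \eqref{eq:h}, Lemma~\ref{lem:chi}, \eqref{eq:above} and \eqref{eq:below}, we conclude that
\[
h_{i+1}-h_i=\sum_{J:\,c(J)<k}(-1)^{|J|}\chi(Z,\cL_J)=\dim\HH^0(Z,\cK_+)\geq0 .\qedhere
\]
\end{proof}

The next proof is Teleman's argument for the quantization theorem~\cite[Section 2]{Teleman}, carried out for the bundles at hand.

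\begin{proof}[Proof of Lemma~\ref{lem:restrict}]
Write $\cL=\cL(t,e)=\cO(d_0,\ldots,d_{n+1})$. For a heavy set $I$, let $S_I$ be the set of points of $Y$ that have $I$ as a cluster. These smooth $G$-invariant subvarieties partition $Y\setminus U$. Remove them from $Y$ one at a time, in order of decreasing $|I|$. Then each $S=S_I$ is closed in the open set $Y'$ from which it is removed. Taking $G$-invariants is exact. By the long exact sequence of cohomology with supports, it thus suffices to show that $H^q_S(Y',\cL)^G=0$ for all $q$.

The normal bundle $\cN$ of $S$ has rank $|I|-1$. Up to a shift of degree, $H^*_S(Y',\cL)$ is the cohomology of the only non-zero local cohomology sheaf of $\cL$ along $S$. This sheaf has an exhaustive equivariant increasing filtration with quotients
\begin{equation}\label{eq:graded}
\cL|_S\otimes\det\cN\otimes\operatorname{Sym}^v\cN,\qquad v\geq0 .
\end{equation}
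It is enough to show that these bundles have no invariant cohomology.

Let $\varphi:S\to\PP^1$ send $y$ to the common value of the $y_j$ with $j\in I$. Then $\cN$ is a direct sum of $|I|-1$ copies of $\varphi^*T_{\PP^1}=\varphi^*\cO(2)$. Moreover, $S$ is the fibre product over $\PP^1$ of copies of $(\PP^1\times\PP^1)\setminus D$, one for each $j\notin I$, where $D$ is the diagonal. In particular, $\varphi$ is affine.

On one such copy, filter the direct image of $\cO(0,d)$ under the first projection by the order of the pole along $D$. The steps of this filtration are the direct images of $\cO(0,d)(uD)=\cO(u,d+u)$ from $\PP^1\times\PP^1$. The step $u=-d-1$ is zero, and there are no higher direct images for $u\geq-d-1$. So restriction to $D$ shows that the successive quotients are $\cO(d+2u)$ for $u\geq-d$, that is, $\cO(-d),\cO(-d+2),\ldots$.

It follows that the direct image of \eqref{eq:graded} under $\varphi$ has an exhaustive equivariant filtration whose quotients are sums of line bundles $\cO(\delta)$ with
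\[
\delta\geq\delta_I:=\sum_{j\in I}d_j-\sum_{j\notin I}d_j+2(|I|-1).
\]
For $\delta>0$, the group $H^1(\PP^1,\cO(\delta))$ vanishes and $H^0(\PP^1,\cO(\delta))$ is a non-trivial irreducible representation. It remains to check that $\delta_I>0$.

Since there are $n+2$ indices,
\[
\delta_I=\sum_{j\in I}(d_j+1)-\sum_{j\notin I}(d_j+1)+n .
\]
Here $d_j+1=tw_j$ for $j\geq1$, and $d_0+1=tw_0+t-n+2e$. Put $g=2w(I)-W$, so that $g\geq1$. Then
\[
\delta_I=\begin{cases}t(g+1)+2e&\text{if }0\in I,\\ t(g-1)+2(n-e)&\text{if }0\notin I.\end{cases}
\]
Both expressions are positive for admissible $(t,e)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:chi}]
We use Lemma~\ref{lem:restrict} and the K\"unneth formula. If $t=0$, all cohomology vanishes, because $\cO(-1)$ has no cohomology on $\PP^1$. Let $t\geq1$, put $r=r(t,e)$, and let $V_t$ be the irreducible representation of $G$ of dimension $t$. Then
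\[
H^q(Z,\cL(t,e))\cong\big(H^q(\PP^1,\cO(r-1))\otimes V_t^{\otimes(n+1)}\big)^G ,
\]
which proves the vanishing statements.

The cohomology of $\cO(r-1)$ is $V_r$ in degree $0$ if $r>0$, is $V_{-r}$ in degree $1$ if $r<0$, and is zero if $r=0$. The character of $V_t$ is $\psi=(x^t-x^{-t})/(x-x^{-1})$. In all three cases, the Euler characteristic is therefore the coefficient of $x^r$ in
\[
(x-x^{-1})\psi^{n+1}=(x^t-x^{-t})\sum_sT_t(s)\,x^{n(t-1)-2s}.
\]
The formula follows, since
\[
r-t=n(t-1)-2\big(t(i+1)-e\big)\qquad\text{and}\qquad r+t=n(t-1)-2(ti-e).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gg}]
We have $\cM_j=\cO(a,1,\ldots,1)^{\otimes(c_j-1)}\otimes\cO(a-2,1,\ldots,1)$. So it suffices to treat $\cO(a',1,\ldots,1)$ for $a'\in\{a,a-2\}$; note that $a'\geq0$. We use the classical bracket invariants.

Let $y\in U$. List the indices cluster by cluster, writing $0$ exactly $a'$ times and every other index once. The list has even length $2l$, where $2l=W+1$ if $a'=a$, and $2l=W-1$ if $a'=a-2$. Each cluster has weight at most $(W-1)/2$, so in both cases it occupies at most $l$ consecutive places. Hence, for $1\leq u\leq l$, the entries in places $u$ and $u+l$ belong to different clusters.

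For each of these $l$ pairs of indices, take the $2\times2$ determinant of the corresponding homogeneous coordinates. The product of these determinants is an invariant section of $\cO(a',1,\ldots,1)$ that does not vanish at $y$.
\end{proof}

\section{On the position of the peak}\label{sec:peak}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
If $0\leq i\leq p-1$, then $2i+1\leq2p-1\leq n-\rho$, so $h_i\leq h_{i+1}$ by Theorem~\ref{thm:growth}. If $p+1\leq i\leq n-2$, then $h_{i+1}\leq h_i$ by Theorem~\ref{thm:decay}. Only the comparison of $h_p$ with $h_{p+1}$ is left undecided, and the sequence is unimodal whichever way it goes. The corollary restates this for $\cc=(1,\ldots,1)$ and for the associated algebras.
\end{proof}

All three outcomes of the remaining comparison occur, as Table~\ref{tab:examples} shows. Its entries are computed from \eqref{eq:h}.

\begin{table}[h]
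\[
\begin{array}{c|c|l|c}
\text{polytope}&p&\text{non-zero entries of the $h^*$-vector}&\text{peak}\\ \hline
\Delta_{3,7}&2&1,\ 28,\ 133,\ 119,\ 21&p\\
\Delta_{2,5}&1&1,\ 5,\ 5&p\text{ and }p+1\\
P_{5,(5,5,5,5)}&1&1,\ 52,\ 68,\ 4&p+1
\end{array}
\]
\caption{The possible positions of the peak.}\label{tab:examples}
\end{table}

Theorem~\ref{thm:main} also applies to slabs. For integers $0\leq k_1<k_2\leq C$, the part of the box where $k_1\leq x_1+\cdots+x_n\leq k_2$ is lattice equivalent to $P_{k_2,(\cc,\,k_2-k_1)}$, see \cite{FM}. In particular, the independence polytope of every uniform matroid has a unimodal $h^*$-vector.

Our argument does not establish the stronger properties of log-concavity or real-rootedness, since these need not pass to the sum \eqref{eq:hmixture}. Nor does it settle the conjecture of De Loera, Haws and K\"oppe for arbitrary matroids.

\begin{thebibliography}{99}

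\bibitem{AG} G. Ambrus and B. G\'argy\'an, \emph{Non-diagonal critical central sections of the cube}, Adv. Math. \textbf{441} (2024); arXiv:2307.03792.

\bibitem{Athanasiadis} C. A. Athanasiadis, \emph{$h^*$-vectors, Eulerian polynomials and stable polytopes of graphs}, Electron. J. Combin. \textbf{11} (2004/06), no. 2, Research Paper 6.

\bibitem{Braun} B. Braun, \emph{Unimodality problems in Ehrhart theory}, in: Recent Trends in Combinatorics, Springer, 2016.

\bibitem{Brenti} F. Brenti, \emph{Unimodal, log-concave and P\'olya frequency sequences in combinatorics}, Mem. Amer. Math. Soc. \textbf{81} (1989), no. 413.

\bibitem{BR} W. Bruns and T. R\"omer, \emph{$h$-vectors of Gorenstein polytopes}, J. Combin. Theory Ser. A \textbf{114} (2007), 65--76.

\bibitem{Darroch} J. N. Darroch, \emph{On the distribution of the number of successes in independent trials}, Ann. Math. Statist. \textbf{35} (1964), 1317--1321.

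\bibitem{DHK} J. A. De Loera, D. C. Haws and M. K\"oppe, \emph{Ehrhart polynomials of matroid polytopes and polymatroids}, Discrete Comput. Geom. \textbf{42} (2009), 670--702.

\bibitem{DNH} E. De Negri and T. Hibi, \emph{Gorenstein algebras of Veronese type}, J. Algebra \textbf{193} (1997), 629--639.

\bibitem{Early} N. Early, \emph{Conjectures for Ehrhart $h^*$-vectors of hypersimplices and dilated simplices}, arXiv:1710.09507.

\bibitem{Ferroni} L. Ferroni, \emph{Unimodality shenanigans in Ehrhart theory}, arXiv:2609.10513.

\bibitem{FH} L. Ferroni and A. Higashitani, \emph{Examples and counterexamples in Ehrhart theory}, arXiv:2307.10852.

\bibitem{FJS} L. Ferroni, K. Jochemko and B. Schr\"oter, \emph{Ehrhart polynomials of rank two matroids}, Adv. in Appl. Math. \textbf{141} (2022).

\bibitem{FM} L. Ferroni and D. McGinnis, \emph{Lattice points in slices of prisms}, arXiv:2202.11808.

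\bibitem{Fu} H. Fu, \emph{Real-rootedness and ultra log-concavity of rank-two matroid Ehrhart $h^*$-polynomials}, arXiv:2609.37439.

\bibitem{Katzman} M. Katzman, \emph{The Hilbert series of algebras of Veronese type}, Comm. Algebra \textbf{33} (2005), 1141--1146.

\bibitem{Kim} D. Kim, \emph{A combinatorial formula for the Ehrhart $h^*$-vector of the hypersimplex}, J. Combin. Theory Ser. A \textbf{173} (2020); arXiv:1810.02255.

\bibitem{Li} N. Li, \emph{Ehrhart $h^*$-vectors of hypersimplices}, Discrete Comput. Geom. \textbf{48} (2012), 847--878.

\bibitem{MFK} D. Mumford, J. Fogarty and F. Kirwan, \emph{Geometric Invariant Theory}, 3rd ed., Springer, 1994.

\bibitem{Simion} R. Simion, \emph{A multiindexed Sturm sequence of polynomials and unimodality of certain combinatorial sequences}, J. Combin. Theory Ser. A \textbf{36} (1984), 15--22.

\bibitem{Teleman} C. Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. (2) \textbf{152} (2000), 1--43.

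\bibitem{Thompson} R. Thompson, \emph{Evaluation of $I_n(b)=2\pi^{-1}\int_0^\infty(\sin x/x)^n\cos(bx)\,dx$ and of similar integrals}, Math. Comp. \textbf{20} (1966), 330--332.

\bibitem{Zhang} \emph{Eventual unimodality of the hypersimplex}, preprint, HAL hal-05747878v1, 2026 (as cited in \cite{Fu}).

\end{thebibliography}

\end{document}
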